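# Ptychographic reconstruction of all pure quantum states with logarithmically many projectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum ptychography estimates a state from Fourier-basis measurements on overlapping parts of it, selected by diagonal projectors. We prove that one random choice of $O(\log d)$ such projectors determines every pure state in dimension $d$, among all density operators, with a stability constant independent of $d$. This number of projectors is optimal up to a constant factor. The state is recovered by a semidefinite program, and a second estimator reaches trace distance $\varepsilon$ with the optimal $O(d/\varepsilon^2)$ copies. States close to rank $r$ are reconstructed from $O(r^2+r\log d)$ projectors, which is optimal for $r\le\log d$. The argument extends to coded diffraction imaging, where it gives uniform recovery with the optimal number of masks.

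---

The cost of reconstructing a quantum state is measured by the number of settings, the difficulty of implementing them, and the number of copies consumed. Purity reduces all three. Five bases identify a pure state [1,2], and three suitably chosen unitaries do so stably in infinite dimension [3]. With shallow Clifford circuits, $O(\log^3d+\log(1/\varepsilon))$ settings achieve the optimal number of copies [4]. All of these schemes must change the measurement basis.

Ptychography, which originates in diffractive imaging [5], keeps the basis fixed. In the quantum version of Fernandes and Neves [6], a projector blocks some levels of the system and the transmitted part is measured in the Fourier basis. Fernandes, Solís-Prosser, and Neves [7] demonstrated this for $d\le32$, using $n=5$ or $n=d$ windows of $\lceil d/2\rceil$ consecutive levels and an iterative algorithm. It was later applied to angular modes [8]. The evidence in [7] concerns randomly drawn, nearly pure states. It does not say which states can be reconstructed, how errors grow with $d$, or how to treat mixed states.

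The closest rigorous results concern coded diffraction, where random masks replace the projectors. The PhaseLift semidefinite program recovers a *fixed* signal from $O(\log^4d)$ masks [9]. This was improved to $O(\log^2d)$ [10] and recently to $O(\log d)$ by Huang and Li [11], who leave open whether one draw of the masks recovers all signals. Cai, Jin, Wu, and Xia [12] proved stability with $O(\log d)$ masks, again for a fixed signal and with noise amplified by $\log^2d$. Specially designed families of $O(\log d)$ complex masks were known to be injective [13].

In this Letter, we prove that $O(\log d)$ random projectors reconstruct all pure states at once, with no dimension-dependent loss of stability, and that fewer cannot. We extend the method to mixed states and bound the number of copies. Finally, we carry the result over to coded diffraction, which answers the question of [11] and removes the logarithmic loss in [12]. The work is entirely theoretical.

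Let $\{|j\rangle\}_{j=0}^{d-1}$ be the computational basis and $|f_k\rangle=d^{-1/2}\sum_j\omega^{jk}|j\rangle$, with $\omega=e^{2\pi i/d}$, the Fourier basis. For each copy of a state $\rho$, one of $n$ diagonal projectors $P_\ell$ is chosen uniformly and applied. The copy is either blocked or gives the outcome $(\ell,k)$, with probability

$$\mathcal A(\rho)_{\ell k}=\frac1n\langle f_k|P_\ell\,\rho\,P_\ell|f_k\rangle .$$

We use $n=2L$ projectors in complementary pairs,

$$P_\ell=\frac{\mathbb 1+D_\ell}{2},\qquad P_{L+\ell}=\frac{\mathbb 1-D_\ell}{2},\qquad \ell=1,\dots,L, \tag{1}$$

where the $D_\ell$ are diagonal with independent fair signs as entries. Each projector transmits about half of the levels, as in [7], but these are no longer consecutive.

We take $d\ge3$ odd. For even $d$, one appends an empty level and uses the $(d+1)$-point transform, which in the setup of [7] only changes the sampled detector positions and their number. Some such change is unavoidable: with the $d$-point transform, no diagonal projector distinguishes the two states $(|0\rangle\pm i|d/2\rangle)/\sqrt2$.

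We write $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_{\rm tr}$ for the operator (or Euclidean), Frobenius, and trace norms, and $\|\cdot\|_1$ for the sum of the moduli of the entries. The letter $r$ refers to the rank of the state, $1\le r\le d$, and $\tau_r(\rho)$ is the sum of all but the $r$ largest eigenvalues of $\rho$. Positive constants $c,C$ may change from line to line and never depend on $d$, $r$, or $n$.

**Theorem 1.** *Let $n\ge Cr(r+\log d)$. With probability at least $1-e^{-cn/r}$ over the projectors (1), all positive semidefinite $\rho$ and $\sigma$ satisfy*

$$\|\sigma-\rho\|_{\rm tr}\le C\left[\sqrt r\,\|\mathcal A(\sigma-\rho)\|_1+\tau_r(\rho)\right]. \tag{2}$$

Since the pairs in (1) are complementary, $\|\mathcal A(H)\|_1\le\|H\|_{\rm tr}/2$ for every Hermitian $H$. For $r=1$, therefore, the distance between a pure state and any other state equals the distance between their data, up to universal factors. An impurity costs only $\tau_1(\rho)\le1-\operatorname{tr}\rho^2$.

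**Theorem 2.** *Consider any $n$ diagonal projectors.*

*(i) If they distinguish all pure states, then $n\ge1+\log_2d$. If they are also windows of cyclically consecutive levels, then $n\ge d/2$.*

*(ii) If (2) holds with constant $C$ and $r<d/4$, then $n\ge r\log(d/4r)\,/\,[2\log(2C+3)]$.*

Thus Theorem 1 is optimal for pure states, and more generally for $r\le\log d$. The five windows of [7] cannot determine all pure states once $d>10$, and scattered levels need exponentially fewer projectors than windows do.

**Theorem 3.** *Fix projectors (1) for which (2) holds. Let $\hat p_{\ell k}$ be the outcome frequencies from $N$ copies of any state $\rho$. Each of the following holds with probability at least $1-\delta$.*

*(i) Every state $\hat\rho$ minimizing $\|\mathcal A(\hat\rho)-\hat p\|_1$, which is a semidefinite program, satisfies*

$$\|\hat\rho-\rho\|_{\rm tr}\le C\left[\sqrt{r\,(nd+\log(1/\delta))/N}+\tau_r(\rho)\right].$$

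*(ii) A minimum-distance estimator $\hat\rho$ of rank at most $r$, defined below, satisfies*

$$\|\hat\rho-\rho\|_{\rm tr}\le C\sqrt r\left[\sqrt{(rd+\log(1/\delta))/N}+\tau_r(\rho)\right].$$

To prove these results, we separate the information on coherences from that on populations. We allow more general masks, which will be needed at the end. Let $(\xi_{\ell j},\zeta_{\ell j})$, for $1\le\ell\le L$ and $0\le j<d$, be independent copies of a pair $(\xi,\zeta)$ such that:

- $\xi$ is complex, $|\xi|\le1$, $E\xi=0$, and $v=E|\xi|^2>0$;
- $d$ is odd, or $v'=E\xi^2$ vanishes;
- $\zeta$ is real, $|\zeta|\le1$, $E\zeta=0$, and $E\zeta^2>0$.

Constants may depend on this law. For the projectors (1), $\xi=\zeta$ is a fair sign. For Hermitian $H$, put

$$q_{\ell k}=\sum_{i\ne j}\bar\xi_{\ell i}\,\xi_{\ell j}\,H_{ij}\,\omega^{(j-i)k},\qquad z_\ell=\sum_j\zeta_{\ell j}H_{jj}.$$

With $\operatorname{av}$ denoting a uniform average over the indicated indices, define the seminorms

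$$S(H)=\operatorname{av}_{\ell,k}\big|q_{\ell k}-\operatorname{av}_{\ell'}q_{\ell'k}\big|,\qquad T(H)=\operatorname{av}_\ell\big|z_\ell-\operatorname{av}_{\ell'}z_{\ell'}\big|.$$

**Proposition.** *If $L\ge Cr(r+\log d)$, then with probability at least $1-e^{-cL/r}$ every Hermitian $H$ of rank at most $r$ satisfies*

$$c\|H\|_F\le S(H)+T(H)\le C\|H\|_F. \tag{3}$$

A direct union bound cannot give (3). There are exponentially many (in $d$) matrices to control, while a sparse matrix involves only $O(L)$ random entries. Sparse matrices, however, have short descriptions, a trade-off exploited for randomized Hadamard transforms in [14]. We use it as follows. We condition on failure and reveal the offending matrix one row at a time, heaviest first. Each row then carries too little information to bias the masks where it matters. Bounding such a bias by relative entropy follows Marton [15] and Russo and Zou [16]. The standard concentration, covering, and martingale inequalities used below can be found in [17,18].

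The first step is a net whose rows have short descriptions.

**Lemma 1.** *For $0<\eta<1$ there is a finite set $\mathcal N$ of pairs $(\Lambda,U)$, with $\Lambda$ a real diagonal $r\times r$ matrix, $\|\Lambda\|_F=1$, and $U$ a $d\times r$ matrix, $\|U\|\le2$, such that:*

*(a) $\Lambda$ takes at most $M$ values and all rows of all $U$ belong to one set of at most $M$ vectors, where $\log M\le C_\eta(r+\log d)$;*

*(b) every Hermitian $H$ of rank at most $r$ with $\|H\|_F=1$ is within Frobenius distance $\eta$ of some $U\Lambda U^\dagger$.*

*Proof.* Write $H=U_0\Lambda_0U_0^\dagger$ with $U_0$ an isometry, and let $\alpha>0$ be small. Choose $\Lambda$ within $\alpha$ of $\Lambda_0$ from a net of the unit sphere with at most $(3/\alpha)^r$ points. Let $\beta_j$ be the norm of row $j$ of $U_0$, rounded up to a positive multiple of $1/d$. Then $\beta_j\le1$ and $\sum_j\beta_j^2\le3r$.

Form $U$ by rounding the real and imaginary parts of the entries in row $j$, independently and without bias, to neighboring multiples of $\alpha\beta_j/\sqrt r$. The new row has norm at most $2\beta_j$. It is therefore specified by $\beta_j$ and a point of $\mathbb Z^{2r}$ of norm at most $2\sqrt r/\alpha$. A volume count leaves at most $d(C/\alpha)^{2r}$ possible rows.

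For a unit vector $y$, the entries $e_j$ of $(U-U_0)y$ are independent, and Hoeffding's inequality gives $E\exp[cr|e_j|^2/(\alpha\beta_j)^2]\le2$. Jensen's inequality, with exponent $\beta_j^2\le1$, then gives

$$E\exp\!\left[cr\|(U-U_0)y\|^2/\alpha^2\right]\le2^{\sum_j\beta_j^2}\le2^{3r}.$$

By a union bound over a $\frac12$-net of at most $5^{2r}$ vectors $y$, some rounding has $\|U-U_0\|\le C\alpha$. Hence $\|H-U\Lambda U^\dagger\|_F\le C\alpha$. Take $\alpha=c\eta$. ∎

The main step controls $S$ on this net. We write $H^{\rm off}$ for the off-diagonal part of $H$.

**Lemma 2.** *There are $c_0,C_0>0$, independent of $\eta$, with the following property. If $L\ge C_\eta r(r+\log d)$, then with probability at least $1-e^{-cL/r}$ every $H=U\Lambda U^\dagger$ from $\mathcal N$ satisfies*

*(a) $S(H)\le C_0$;*

*(b) $S(H)\ge c_0$ whenever $\|H^{\rm off}\|_F\ge1/2$.*

*Proof.* Let $\kappa>0$ be a small constant, and let $G$ be the event that

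$$\big|\operatorname{av}_\ell|\xi_{\ell i}|^2-v\big|\le\kappa,\qquad \big|\operatorname{av}_\ell\xi_{\ell i}\xi_{\ell j}\big|\le\kappa\qquad\text{for all }i\ne j. \tag{4}$$

By Hoeffding's inequality, $G$ fails with probability at most $Cd^2e^{-c\kappa^2L}$. Let $B$ be the event that $G$ holds and (a) fails somewhere on $\mathcal N$, or else the corresponding event for (b). We bound its probability $p$, which we may assume positive.

From now on we condition on $B$, and $(\Lambda,U)$ is the first failing pair in a fixed enumeration of $\mathcal N$. The symbol $E$ denotes the conditional expectation, and $\mathbb E=E\operatorname{av}_{\ell,k}$.

*Step 1: revealing the rows.* Order the levels as $\pi_1,\dots,\pi_d$ so that $h_t=\|\Lambda u_t\|$ is nonincreasing, where $u_t=U^\dagger|\pi_t\rangle$. Ties are broken by a fixed rule. Relabel accordingly, so that $H_{st}=u_s^\dagger\Lambda u_t$ and $\xi_{\ell t}$ stands for $\xi_{\ell\pi_t}$. Put $\chi_t=\omega^{k\pi_t}$. Since $\|U\|\le2$,

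$$\sum_th_t^2\le4,\qquad\sum_t\|u_t\|^2\le4r,\qquad\sum_s|H_{st}|^2\le4h_t^2. \tag{5}$$

Reveal $\Lambda$ first. Then, for $t=1,\dots,d$, reveal the label $(\pi_t,u_t)$, followed by $\xi_{1t},\dots,\xi_{Lt}$ one at a time. Let $\nu$ be the law of $\xi$, and $\nu_{\ell t}$ the law of $\xi_{\ell t}$ given everything revealed before it. Let $K_{\ell t}$ be the relative entropy of $\nu_{\ell t}$ with respect to $\nu$, and $\gamma_{\ell t}$ their $L^1$ distance. Pinsker's inequality gives $\gamma_{\ell t}^2\le2K_{\ell t}$.

Fix $x>0$ and let $m(x)$ be the number of $t$ with $h_t^2>x$. Stop the record at the first label with $h_t^2\le x$, or at the end if there is none. The stopped record contains $m(x)$ columns of mask entries and at most $m(x)+1$ labels.

Compare its law with a reference law in which $\Lambda$ is uniform, each label is uniform among unused levels and allowed rows, and the mask entries are independent with law $\nu$. Prescribe $\Lambda$ and the labels of a stopped record with $m$ columns. The probability that these occur and that the entries lie in a set $A$ is at most $p^{-1}\nu^{\otimes Lm}(A)$. Under the reference law it is at least $M^{-1}(dM)^{-m-1}\nu^{\otimes Lm}(A)$. The likelihood ratio is therefore at most $p^{-1}M(dM)^{m+1}$.

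Apply the chain rule for relative entropy, and drop the nonnegative terms due to $\Lambda$ and the labels:

$$E\sum_{t\le m(x)}\sum_\ell K_{\ell t}\le\log\frac1p+\log M+\big(E\,m(x)+1\big)\log(dM).$$

Integrate over $0<x<4$, using $\int_0^4m(x)\,dx=\sum_th_t^2\le4$. This gives

$$\theta:=\mathbb E\sum_th_t^2\gamma_{\ell t}^2\le\frac{8\log(1/p)+24\log(dM)}{L}. \tag{6}$$

*Step 2: removing the bias.* Write $\xi_{\ell t}=g_{\ell t}+\mu_{\ell t}$, where $g_{\ell t}$ is the mean of $\nu_{\ell t}$. Then $|g_{\ell t}|\le\min(1,\gamma_{\ell t})$. The $\mu_{\ell t}$ are martingale differences in the order of revelation, and $|\mu_{\ell t}|\le2$. We suppress $\ell$ and $k$ where possible.

Let $\tilde q$ be $q$ with $\xi$ replaced by $\mu$. Then

$$q-\tilde q=\operatorname{Re}\sum_{s\ne t}\overline{(\xi_s+\mu_s)\chi_s}\;H_{st}\;g_t\chi_t .$$

With the terms $s=t$ included, this sum is the inner product of $\sum_s(\xi_s+\mu_s)\chi_su_s$ and $\sum_tg_t\chi_t\Lambda u_t$. The coefficients of the $\chi$'s do not depend on $k$. By Parseval's identity and (5), the squared norms of the two vectors have $k$-averages at most $36r$ and $\sum_th_t^2\gamma_t^2$. The terms $s=t$ contribute at most $3\sum_t\|u_t\|h_t\gamma_t$. The Cauchy–Schwarz inequality now gives

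$$\mathbb E|q-\tilde q|\le12\sqrt{r\theta}. \tag{7}$$

*Step 3: the second moment.* We have $\tilde q=\sum_t\Delta_t$, where

$$\Delta_t=2\operatorname{Re}(\mu_t\chi_t\bar b_t),\qquad b_t=\sum_{s<t}H_{ts}\mu_s\chi_s .$$

For fixed $k$, both $b_{\ell t}$ and $\chi_t$ are known before $\xi_{\ell t}$ is revealed. The $\Delta_{\ell t}$, over all $(\ell,t)$, are thus martingale differences and are orthogonal. In particular,

$$\mathbb E\,\tilde q^2=\mathbb E\sum_t\Delta_t^2,\qquad\mathbb E(\operatorname{av}_\ell\tilde q)^2=\frac1L\,\mathbb E\,\tilde q^2. \tag{8}$$

The conditional means of $|\mu_t|^2$ and $\mu_t^2$ differ from $v$ and $v'$ by at most $2\gamma_t$. Parseval's identity and (5) give $\operatorname{av}_k|b_t|^2\le16h_t^2$, and $\mathbb E\sum_th_t^2\gamma_t\le2\sqrt\theta$. Hence

$$\mathbb E\,\tilde q^2=2\,\mathbb E\sum_t\left[v|b_t|^2+\operatorname{Re}\big(v'\chi_t^2\,\bar b_t^{\,2}\big)\right]+O(\sqrt\theta). \tag{9}$$

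Let $b_t'$ be $b_t$ with $\mu$ replaced by $\xi$. Then

$$\mathbb E\sum_t|b_t-b_t'|^2=\mathbb E\sum_{s<t}|H_{ts}|^2|g_s|^2\le4\theta .$$

The sums $\mathbb E\sum_t|b_t|^2$ and $\mathbb E\sum_t|b_t'|^2$ are at most $64$. We may therefore replace $b_t$ by $b_t'$ in (9) at a further cost $O(\sqrt\theta)$. By (4),

$$\operatorname{av}_{\ell,k}\sum_t|b_t'|^2=\frac v2\|H^{\rm off}\|_F^2+O(\kappa).$$

If $v'=0$, the second term in (9) is absent. Otherwise $d$ is odd, and

$$\operatorname{av}_k\,\chi_t^2\,\overline{b_t'}^{\,2}=\sum_{\substack{s,s'<t\\ \pi_s+\pi_{s'}\equiv2\pi_t\ (\mathrm{mod}\ d)}}H_{st}H_{s't}\,\bar\xi_s\bar\xi_{s'} .$$

Oddness forces $s\ne s'$, and each of $s,s'$ determines the other. By (4) and (5), the average over $\ell$ has modulus at most $\kappa\sum_s|H_{st}|^2\le4\kappa h_t^2$. In both cases,

$$\mathbb E\,\tilde q^2=v^2\,E\|H^{\rm off}\|_F^2+O(\kappa+\sqrt\theta). \tag{10}$$

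*Step 4: the fourth moment.* Fix $k$ and put $w_{\ell t}=\sum_{s<t}\mu_{\ell s}\chi_su_s\in\mathbb C^r$, so that $b_{\ell t}=(\Lambda u_t)^\dagger w_{\ell t}$. For the martingale $W_t=(w_{1t},\dots,w_{Lt})$, consider the norm

$$\|W_t\|_*=\sup_{\|y\|=1}\left(\operatorname{av}_\ell|y^\dagger w_{\ell t}|^4\right)^{1/4}.$$

Cauchy–Schwarz gives $(\sum_t|b_t|^2)^2\le4\sum_{t:\,h_t>0}|b_t|^4/h_t^2$, whose average over $\ell$ is at most $16\max_t\|W_t\|_*^4$. Burkholder's inequality, followed by Doob's maximal inequality, yields

$$E\operatorname{av}_\ell\tilde q^4\le C\,E\operatorname{av}_\ell\Big(\sum_t|b_t|^2\Big)^2\le C\,E\|W_{d+1}\|_*^4 .$$

Write $w_\ell=w_{\ell,d+1}$. For fixed unit vectors $y\in\mathbb C^r$ and $a\in\mathbb C^L$, the quantity $\operatorname{Re}\sum_\ell\bar a_\ell\,y^\dagger w_\ell$ is a sum of martingale differences. These have the predictable bounds $2|a_\ell||y^\dagger u_t|$, whose squares always sum to at most $4\|Uy\|^2\le16$. By the Azuma–Hoeffding argument, it exceeds $x$ with probability at most $e^{-x^2/32}$.

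Take a union bound over $1\le m\le L$, over the supports of size $m$ for $a$, and over $\frac14$-nets for $a$ and $y$. With probability at least $1-e^{-x}$, for all $m$ and all unit $y$, the $m$ largest values of $|y^\dagger w_\ell|^2$ sum to at most $C[r+x+m\log(eL/m)]$. The $m$-th largest is then at most $C[(r+x)/m+\log(eL/m)]$. Squaring and summing over $m$ gives $\|W_{d+1}\|_*^4\le C[1+(r+x)^2/L]$. We integrate this tail bound and use $L\ge r^2$ to obtain

$$\mathbb E\,\tilde q^4\le C. \tag{11}$$

*Step 5: conclusion.* By (7), (8), and (11),

$$\big|E\,S(H)-\mathbb E|\tilde q|\big|\le24\sqrt{r\theta}+C/\sqrt L .$$

None of the constants in (7)–(11) depends on $\eta$. Suppose that $r\theta\le\theta_0$, for a sufficiently small constant $\theta_0$.

If $B$ is the failure of (a), then (11) bounds $E\,S(H)$ by a constant. Taking $C_0$ larger than this constant gives a contradiction.

If $B$ is the failure of (b), then $\|H^{\rm off}\|_F\ge1/2$ throughout $B$. For small $\kappa$ and $\theta_0$, (10) gives $\mathbb E\,\tilde q^2\ge v^2/8$. Hölder's inequality gives

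$$\mathbb E|\tilde q|\ge(\mathbb E\,\tilde q^2)^{3/2}(\mathbb E\,\tilde q^4)^{-1/2}\ge2c_0,$$

where the last inequality defines the constant $c_0$. For small $\theta_0$ and large $L$ we get $E\,S(H)>c_0$, again a contradiction.

Hence $r\theta>\theta_0$. Since $\log(dM)\le C_\eta(r+\log d)$, the hypothesis on $L$ and (6) give $p\le e^{-\theta_0L/(16r)}$. Adding the probabilities of the two events $B$ and of the complement of $G$ proves the lemma. ∎

*Proof of the Proposition.* Take $\eta=\min\{1/6,\,c_0/(8C_0)\}$ and assume the event of Lemma 2. Let $S^*$ be the supremum of $S(H)$ over Hermitian $H$ of rank at most $r$ with $\|H\|_F=1$.

Such an $H$ differs from a net matrix by a sum of two Hermitian matrices, each of rank at most $r$ and Frobenius norm at most $\eta$. Thus $S^*\le C_0+2\eta S^*$, and so $S^*\le2C_0$. If $\|H^{\rm off}\|_F\ge2/3$, the net matrix meets the condition in (b), so $S(H)\ge c_0-4\eta C_0\ge c_0/2$.

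For the diagonal, put $T_0(x)=\operatorname{av}_\ell|\sum_j\zeta_{\ell j}x_j|$ for $x\in\mathbb R^d$. Comparing second and fourth moments gives $c_1\|x\|\le ET_0(x)\le\|x\|$ for a constant $0<c_1\le1$. Symmetrization and contraction give

$$E\sup_{\|x\|_1\le1}|T_0(x)-ET_0(x)|\le C\sqrt{\log(2d)/L}.$$

Changing one mask alters this supremum by at most $1/L$. If $x$ is the diagonal of $H$, we also have $|T(H)-T_0(x)|\le\|x\|_1\max_j|\operatorname{av}_\ell\zeta_{\ell j}|$.

The bounded-differences and Hoeffding inequalities therefore show that, with probability at least $1-e^{-cL/r}$, all $H$ satisfy

$$|T(H)-ET_0(x)|\le\frac{c_1\|x\|_1}{4\sqrt r}.$$

For rank at most $r$ and $\|H\|_F=1$, we have $\|x\|_1\le\|H\|_{\rm tr}\le\sqrt r$. Hence $T(H)\le2$. If $\|H^{\rm off}\|_F<2/3$, then $\|x\|>2/3$ and $T(H)\ge c_1/3$. Together with the bounds on $S$, this proves (3). ∎

We pass from (3) to recovery by the usual route from restricted isometry to positive semidefinite matrices [19,20].

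*Proof of Theorem 1.* Apply the Proposition at rank $r'=\min(Jr,d)$, with $J$ a large integer constant. Split $H=\sigma-\rho$ into spectral blocks $H_1,H_2,\dots$ of $r'$ eigenvalues each, in decreasing order of modulus. Then $\sum_{i\ge2}\|H_i\|_F\le\|H\|_{\rm tr}/\sqrt{Jr}$, the sum being empty if $r'=d$. Use the lower bound in (3) for $H_1$ and the upper bound for the other blocks:

$$\|H\|_F\le C\,[S(H)+T(H)]+C\|H\|_{\rm tr}/\sqrt{Jr}.$$

Since $-H\le\rho$, the ordered eigenvalues of $-H$ are at most those of $\rho$. The negative part of $H$ thus has trace at most $\sqrt r\|H\|_F+\tau_r(\rho)$, and

$$\|H\|_{\rm tr}\le|\operatorname{tr}H|+2\sqrt r\|H\|_F+2\tau_r(\rho).$$

For large enough $J$, the last two displays give

$$\tfrac34\|H\|_{\rm tr}\le|\operatorname{tr}H|+C\sqrt r\,[S(H)+T(H)]+2\tau_r(\rho). \tag{12}$$

It remains to bound the right side by the data. Let $I^+_{\ell k}=nd\,\mathcal A(H)_{\ell k}$ and $I^-_{\ell k}=nd\,\mathcal A(H)_{L+\ell,k}$, so that $\operatorname{av}_{\ell,k}(|I^+|+|I^-|)=2\|\mathcal A(H)\|_1$. From (1),

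$$2(I^+_{\ell k}+I^-_{\ell k})=q_{\ell k}+\operatorname{tr}H+d\langle f_k|H|f_k\rangle,$$

$$\operatorname{av}_k(I^+_{\ell k}-I^-_{\ell k})=z_\ell,\qquad\operatorname{av}_k(I^+_{\ell k}+I^-_{\ell k})=\operatorname{tr}H .$$

Terms independent of $\ell$ cancel in $S$. Hence $S(H)$, $T(H)$, and $|\operatorname{tr}H|$ are at most $8$, $4$, and $2$ times $\|\mathcal A(H)\|_1$, respectively. Substitution in (12) gives (2). ∎

*Proof of Theorem 2.* (i) Let $A_j$ be the set of projectors that transmit level $j$. The data of $|j\rangle$ depend only on $A_j$, so these sets must be distinct (compare [10, Lemma 19]). If $A_i$ and $A_j$ were disjoint, the states $(|i\rangle\pm|j\rangle)/\sqrt2$ would have the same data. The family $\{A_j\}$ therefore never contains both a set and its complement, and $d\le2^{n-1}$.

For windows, $A_j\ne A_{j+1}$ requires a window edge between the two levels. There are $d$ cyclic gaps and at most $2n$ edges, so $d\le2n$.

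(ii) We adapt a packing argument from compressed sensing [21, Ch. 10]. There are at least $(d/4r)^{r/2}$ sets of $r$ levels whose pairwise intersections have fewer than $r/2$ elements [21, Lemma 10.12]. The uniform mixtures on two such sets satisfy $\|\rho_A-\rho_{A'}\|_{\rm tr}\ge1$.

Let $Z=Z_+-Z_-$ be any real diagonal matrix, split into positive and negative parts, with $\mathcal A(Z)=\mathcal A(\rho_A-\rho_{A'})$. Then $\rho_A+Z_-$ and $\rho_{A'}+Z_+$ have the same data, and $\tau_r(\rho_A+Z_-)\le\|Z\|_{\rm tr}$. By (2), $1-\|Z\|_{\rm tr}\le C\|Z\|_{\rm tr}$.

Now take the real diagonal matrices modulo $\ker\mathcal A$, with the quotient trace norm. This space has dimension at most $n$, because the data of a diagonal matrix do not depend on $k$. The $\rho_A$ lie in its unit ball and are $1/(C+1)$-separated. Comparing volumes gives $(d/4r)^{r/2}\le(2C+3)^n$. ∎

*Proof of Theorem 3.* (i) By Cauchy–Schwarz, $E\|\hat p-\mathcal A(\rho)\|_1\le\sqrt{nd/N}$. By bounded differences, this norm exceeds its mean by at most $\sqrt{2\log(1/\delta)/N}$ with probability at least $1-\delta$. Minimality gives $\|\mathcal A(\hat\rho-\rho)\|_1\le2\|\hat p-\mathcal A(\rho)\|_1$, and (2) applies.

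(ii) We use Yatracos's estimator [22]. Let $\mathcal Y$ consist of the sets $\{(\ell,k):\mathcal A(\sigma-\sigma')_{\ell k}>0\}$, with $\sigma,\sigma'$ states of rank at most $r$. Define $\hat\rho$ as a minimizer, over such states, of

$$\Phi(\sigma)=\max_{Y\in\mathcal Y}\Big|\sum_{(\ell,k)\in Y}\big(\mathcal A(\sigma)_{\ell k}-\hat p_{\ell k}\big)\Big| .$$

Writing $\sigma=XX^\dagger$ and $\sigma'=X'X'^\dagger$ shows that membership in a set of $\mathcal Y$ is the positivity of a quadratic polynomial in $4rd$ real parameters. Such a class has Vapnik–Chervonenkis dimension $O(rd)$ [23]. The uniform law of large numbers [17] and bounded differences then give, with probability at least $1-\delta$,

$$\Phi(\rho)\le\varepsilon_N:=C\sqrt{(rd+\log(1/\delta))/N}.$$

Let $\rho'$ be the normalized truncation of $\rho$ to its $r$ largest eigenvalues. Then $\|\rho-\rho'\|_{\rm tr}=2\tau_r(\rho)$, so $\Phi(\hat\rho)\le\Phi(\rho')\le\varepsilon_N+\tau_r(\rho)$. The sets where $\mathcal A(\hat\rho-\rho')$ is positive and where it is negative both belong to $\mathcal Y$. Hence $\|\mathcal A(\hat\rho-\rho')\|_1\le4[\varepsilon_N+\tau_r(\rho)]$. Applying (2) to $\hat\rho$ and $\rho'$, for which $\tau_r(\rho')=0$, completes the proof. ∎

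For pure states, Theorem 3(ii) reaches trace distance $\varepsilon$ with $O(d/\varepsilon^2)$ copies. No measurement does better, even a collective one [24]. The $O(\log d)$ settings are fixed once for all states and all accuracies, whereas the number used in [4] is larger and grows with the accuracy. For rank $r$, the count $O(r^2d/\varepsilon^2)$ is within a factor $\log(1/\varepsilon)$ of the lower bound in [25] for nonadaptive single-copy measurements.

These guarantees have limits. We know no efficient algorithm for the minimum-distance estimator. Our bound for the semidefinite program needs $O(d\log d/\varepsilon^2)$ copies of a pure state, and the postprocessing of [4] is faster than either. The constants are not optimized, so we claim no practical advantage at the dimensions of [7], and we prove nothing about the iterative algorithm used there. For $r\gg\log d$, Theorems 1 and 2 leave a gap between $r^2$ and $r\log(d/r)$.

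The same argument covers the masks used in classical imaging.

**Theorem 4.** *Let $D_1,\dots,D_L$ be diagonal, with independent entries distributed as a bounded, centered complex variable of nonconstant modulus. Suppose that $d\ge2$ is odd or that the square of this variable has mean zero. Put*

$$\mathcal B(H)_{\ell k}=\frac1L\langle f_k|D_\ell HD_\ell^\dagger|f_k\rangle .$$

*If $L\ge Cr(r+\log d)$, then with probability at least $1-e^{-cL/r}$ inequality (2) holds for all positive semidefinite $\rho,\sigma$, with $\mathcal B$ in place of $\mathcal A$. The constants depend only on the mask distribution.*

*Proof.* Rescale so that the entries are $\bar\xi_{\ell j}$ with $|\xi|\le1$, and set $\zeta=|\xi|^2-v$. Then

$$Ld\,\mathcal B(H)_{\ell k}=q_{\ell k}+z_\ell+v\operatorname{tr}H,\qquad\operatorname{av}_kq_{\ell k}=0 .$$

It follows that $S(H)\le4\|\mathcal B(H)\|_1$ and $T(H)\le2\|\mathcal B(H)\|_1$. Except with probability $2de^{-cL}$, we have $\max_j|\operatorname{av}_\ell\zeta_{\ell j}|\le v/4$. In that case $|\operatorname{tr}H|\le\|\mathcal B(H)\|_1/v+\|H\|_{\rm tr}/4$. Substitute these bounds in (12). ∎

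These hypotheses include the mask models of [9–12]. For $r=1$, one draw of $O(\log d)$ masks makes $xx^\dagger$ the only positive semidefinite matrix consistent with the intensities of $x$, for every $x\in\mathbb C^d$. This is the uniform guarantee asked for in [11].

If the $Ld$ unnormalized intensities $Ld\,\mathcal B(xx^\dagger)_{\ell k}$ carry an error $e$, every positive semidefinite least-squares fit $\hat X$ satisfies

$$\|\hat X-xx^\dagger\|_{\rm tr}\le C\,\|e\|/\sqrt{Ld}.$$

This follows from (2), because the fitted and true intensities differ by at most $2\|e\|$ in Euclidean norm. It removes the factor $\log^2d$ from the bound of [12] and gives the noise scaling conjectured by Soltanolkotabi, as recounted there.

We have shown that quantum ptychography reconstructs all pure states, and all states of low rank, from one fixed family of mode blockers and a single measurement basis. For pure states, the number of projectors, the stability, and the number of copies are all of optimal order. It remains open whether $O(r\log d)$ projectors suffice at every rank, and whether an efficient algorithm attains the optimal number of copies.
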